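\documentclass[oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\W}{\mathcal W}
\newcommand{\Ar}{\mathcal A}
\newcommand{\Ll}{\mathcal L}
\newcommand{\I}{\mathcal I}
\newcommand{\D}{\mathcal D}
\newcommand{\Cp}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}

\title[The free boundary Willmore flow of discs]{The free boundary Willmore flow of discs:\\ convergence and collapse to round half-points}
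\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Willmore flow of discs which meet a support surface in $\R^3$ orthogonally. Outside a convex body of positive mean curvature, every disc with energy below $4\pi$ stays embedded, and it either subconverges to a Willmore disc or shrinks to a round half-point in finite time, at the rate $(T-t)^{1/3}$. Outside a ball it always shrinks. We also prove global existence for the area-preserving flow with arbitrary area outside convex bodies, and a convergence theorem inside the ball. The proofs combine a Li--Yau inequality for convex supports with an energy estimate for the normal speed.
\end{abstract}

\maketitle

\section{Introduction}

The integral of the squared mean curvature was introduced by Germain and Poisson as a two-dimensional counterpart of Euler's elastic energy. Let $\Sigma$ be a compact, connected, oriented surface and $f\colon\Sigma\to\R^3$ an immersion with metric $g$, area measure $\mu$ and unit normal $\nu$. Write $A_{ij}=\langle\partial_{ij}f,\nu\rangle$, $H=\operatorname{tr}_gA$ and $A^0=A-\frac12Hg$. The \emph{Willmore energy} of $f$ is
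\[
\W(f)=\frac14\int_\Sigma H^2\dd\mu .
\]
Closed surfaces with $\W<8\pi$ are embedded \cite{LY}. A Willmore sphere is round if it is embedded, or if its energy is less than $16\pi$ \cite{Bry}.

For surfaces which meet a given support orthogonally, small area-constrained critical discs are constructed in \cite{AK}. A reflection principle is proved in \cite{KL}, a Li--Yau inequality in the ball in \cite{Vol}, and a compactness theory for branched immersions in \cite{GWZ}.

\subsection{The Willmore flow}

A family of immersions is a Willmore flow if
\begin{equation}\label{flow}
\langle\partial_tf,\nu\rangle=V:=-\big(\Delta H+|A^0|^2H\big)+\lambda(t)H .
\end{equation}
We call it
\begin{enumerate}
\item \emph{unconstrained} if $\lambda\equiv0$;
\item \emph{area-preserving} if $\lambda(t)$ is chosen such that $\int HV\dd\mu=0$.
\end{enumerate}
Kuwert and Sch\"atzle \cite{KS02,KS04} proved that the unconstrained flow takes every sphere with $\W\le8\pi$ to a round one, and this constant is optimal \cite{Bla09}. A closed surface cannot shrink to a round point, because blow-ups at singularities are never compact \cite{CFS}. Such a collapse does occur if area or volume terms are added to the energy \cite{MW,Bla18}. For clamped boundary conditions, Blatt and Schlierf \cite{BS} recently developed a blow-up theory and proved global existence in genus zero below a Li--Yau threshold.

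\subsection{Free boundary Willmore flows and main results}

Let $M\subseteq\R^3$ be a smooth, closed, connected, embedded surface with unit normal $\xi$. Set $A^M(X,Y)=\langle D_X\xi,Y\rangle$ and $H^M=\operatorname{tr}A^M$. We call $(M,\xi)$ a \emph{convex support} if $M$ bounds a convex domain $\Omega$ and $\xi$ points outwards. In that case $A^M\ge0$.

From now on $\partial\Sigma\ne\emptyset$, $\eta$ is the \emph{inner} unit conormal, and $D$ is the closed unit disc. The orthogonality condition and the natural third-order condition read
\begin{align}
f\in M,\qquad\partial_\eta f&=\xi\circ f&&\text{on }\partial\Sigma,\label{bc1}\\
\partial_\eta H&=qH,\quad q:=A^M(\nu,\nu)&&\text{on }\partial\Sigma.\label{bc3}
\end{align}
By a \emph{flow} we mean a maximal solution $f\colon[0,T)\times\Sigma\to\R^3$ of \eqref{flow}--\eqref{bc3} whose initial datum $f_0$ is smooth and satisfies \eqref{bc1} and \eqref{bc3}; see Proposition~\ref{ste}. Smooth convergence is always understood up to reparametrization.

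The corresponding problem for curves is treated by Dall'Acqua and Schlierf \cite{DS}. They prove global existence and subconvergence of the length-preserving elastic flow under a non-flatness condition, which holds on convex supports. For surfaces and curved supports, the results in the literature are perturbative. Metsch \cite{Met} studies the area-preserving flow near small half-spheres. Dall'Acqua, Rupp, Sch\"atzle and Schlierf \cite{DRSS} show that the unconstrained flow converges if $M$ is analytic and $f_0$ is $C^{4,\alpha}$-close to a local minimizer.

We describe the flow for large initial data. If the support is a plane, reflection and \cite{KS04} show that discs with $\W\le4\pi$ converge to half-spheres. A curved support leads to a different behavior.

\begin{definition}
A flow \emph{shrinks to a round half-point} if $T<\infty$ and there is $p_*\in M$ with $H^M(p_*)>0$ such that
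\[
\frac{f(t,\cdot)-p_*}{\big(3H^M(p_*)(T-t)\big)^{1/3}}
\]
converges smoothly, as $t\nearrow T$, to an embedding onto $\{x\in\Sp^2\mid\langle x,\xi(p_*)\rangle\ge0\}$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Let $(M,\xi)$ be a convex support with $H^M>0$, and let $f$ be an unconstrained flow of discs with $\W(f_0)<4\pi$. Then each $f(t,\cdot)$ is an embedding whose interior is disjoint from $\overline\Omega$, and exactly one of the following holds.
\begin{enumerate}[(a)]
\item $T=\infty$, and every sequence $t_j\nearrow\infty$ has a subsequence along which $f(t_j,\cdot)$ converges smoothly to an embedded Willmore disc satisfying \eqref{bc1} and \eqref{bc3}. If $M$ is analytic, the whole flow converges.
\item The flow shrinks to a round half-point.
\end{enumerate}
If $\Omega$ is a ball, then every unconstrained flow of discs with $\W(f_0)\le4\pi$ shrinks to a round half-point.
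\end{theorem}

Both alternatives occur, see Remark~\ref{both}. The last statement is a fourth-order analog of the theorems of Huisken \cite{Hui} and Stahl \cite{Sta} on mean curvature flow, with an energy bound in place of convexity of the initial surface. The singularity in (b) is of type II: the curvature grows like $(T-t)^{-1/3}$, while the scaling of \eqref{flow} suggests $(T-t)^{-1/4}$. To the best of our knowledge, these are the first finite-time singularities found for the free boundary Willmore flow.

The rate has a simple formal explanation. A half-sphere of small radius $r$ has energy close to $2\pi+\pi H^Mr$, cf.\ \cite{AK}, and the gradient flow of this expression is $r'=-H^M/r^2$. Accordingly, the collapse does not depend on convexity.

\begin{theorem}\label{local}
Let $(M,\xi)$ be arbitrary, let $p\in M$ with $H^M(p)>0$, and let $w<4\pi$. There is $\delta>0$ such that every unconstrained flow of discs with $\W(f_0)\le w$ and $f_0(D)\subseteq B_\delta(p)$ shrinks to a round half-point.
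\end{theorem}

Every closed surface has a point with $H^M>0$ for its outer normal. So on every support there is an open set of initial data which become singular in finite time.

Fixing the area prevents the collapse. The next result is the two-dimensional version of the theorem of \cite{DS} on convex supports. In contrast to \cite{Met}, the area is arbitrary.

\begin{theorem}\label{area}
Let $(M,\xi)$ be a convex support and $f$ an area-preserving flow of discs with $\W(f_0)<4\pi$. Then $T=\infty$, the flow stays embedded, and it subconverges smoothly to embedded discs satisfying \eqref{bc1}, \eqref{bc3} and $\Delta H+|A^0|^2H=\lambda H$ with $\lambda\in\R$. If $M$ is analytic, the whole flow converges. In the class of convex supports, $4\pi$ cannot be replaced by a larger constant.
\end{theorem}

Inside the ball, the flow finds minimal surfaces under assumptions on two integral quantities.

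\begin{theorem}\label{ball}
Let $M=\Sp^2$ and $\xi(x)=-x$. For every $\ell<4\pi$ there is $\varepsilon>0$ such that every unconstrained flow of discs with $\W(f_0)\le\varepsilon$ and initial boundary length at most $\ell$ exists globally and converges smoothly to an equatorial disc.
\end{theorem}

We do not decide whether $4\pi$ is optimal for the collapse in Theorem~\ref{main}, or whether analyticity is needed for full convergence.

Let us outline the proofs. We need neither the localized integral estimates of \cite{KS02} nor a lifespan theorem as in \cite{BS}. In \cite{DS}, one differentiates the $L^2$-norm of a quantity adapted to the boundary conditions and closes Gronwall's inequality with the dissipated energy. We follow this idea with the normal speed, which satisfies the same Robin condition as $H$. For $v=\|V\|_{L^2}$ we obtain
\begin{equation}\label{key1}
\frac{\mathrm d}{\mathrm dt}v^2\le C\big(1+\|A\|_\infty^4+\lambda^2+v^2\big)v^2 .
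\end{equation}
The second ingredient is an estimate for a single disc of area $\Ar$, namely
\begin{equation}\label{key2}
\|A\|_\infty^2\le C\big(\Ar^{-1}+|\lambda|+v\big).
\end{equation}
It is proved by blow-up, using \cite{KS04,Bry} and a Li--Yau inequality for arbitrary convex supports. Since $v^2$ is integrable in time, these two estimates exclude every singularity except the loss of all area. For small discs we then derive the law for $r$ stated above, with an error which is again controlled by $v^2$.

\subsection{Structure of the article}

Section~\ref{sec:prelim} contains the basic identities and the Li--Yau inequalities. Section~\ref{sec:ste} treats short-time existence. In Section~\ref{sec:long} we prove \eqref{key1} and \eqref{key2}, and then the four theorems. Higher regularity and the \L ojasiewicz--Simon argument are in the appendix.

\section{Preliminaries}\label{sec:prelim}

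\subsection{Evolution equations and natural boundary conditions}

We write $\Ar$ for the area, $\Ll$ for the boundary length, $K$ for the Gauss curvature, and $\tau$ and $k_g$ for the unit tangent and geodesic curvature of $\partial\Sigma$. The norms of $L^p$ and $W^{k,p}$ with respect to $g$ are $\|\cdot\|_p$ and $\|\cdot\|_{k,p}$. We abbreviate integrals over $\Sigma$ and $\partial\Sigma$ by $\int$ and $\int_\partial$. Constants may depend on $M$.

Let $f$ satisfy \eqref{bc1}. Differentiating $\langle\tau,\xi\rangle=\langle\nu,\xi\rangle=0$ along $\partial\Sigma$ gives
\begin{equation}\label{bdry}
k_g=-A^M(\tau,\tau),\qquad A(\tau,\eta)=A^M(\tau,\nu).
\end{equation}
Since $K=\frac14H^2-\frac12|A^0|^2$, the Gauss--Bonnet theorem becomes
\begin{equation}\label{GB}
\W=2\pi\chi(\Sigma)+\int_\partial A^M(\tau,\tau)+\frac12\int|A^0|^2 .
\end{equation}
For a vector field $X$ on $\R^3$ we have
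\begin{equation}\label{div}
\int\Div_fX=-\int H\langle X,\nu\rangle-\int_\partial\langle X,\xi\rangle .
\end{equation}
Let $m\le\Ar$ be the area of the part of $f$ within distance one of $M$. Taking for $X$ an extension of $\xi$ supported in that region, we find
\begin{equation}\label{length}
\Ll\le C\big(m+\sqrt{\W m}\big).
\end{equation}

For a smooth family satisfying \eqref{bc1}, the tangential velocity is tangent to $\partial\Sigma$ along the boundary. It can therefore be removed by reparametrization. If $\partial_tf=\varphi\nu$, then
\begin{equation}\label{evol}
\begin{gathered}
\partial_tg=-2\varphi A,\qquad\partial_t\dd\mu=-\varphi H\dd\mu,\qquad\partial_t\nu=-\nabla\varphi,\\
\partial_tA_{ij}=\nabla^2_{ij}\varphi-\varphi A_{ik}A^k_j,\qquad\partial_tH=\Delta\varphi+|A|^2\varphi .
\end{gathered}
\end{equation}
Differentiating $\langle\nu,\xi\circ f\rangle=0$ in time yields
\begin{equation}\label{robin}
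\partial_\eta\varphi=q\varphi\quad\text{on }\partial\Sigma .
\end{equation}
Consequently,
\begin{equation}\label{firstvar}
\frac{\mathrm d}{\mathrm dt}\W=\frac12\int\big(\Delta H+|A^0|^2H\big)\varphi+\frac12\int_\partial(\partial_\eta H-qH)\varphi .
\end{equation}

For a single immersion and a number $\lambda$, we define $V$ by the right-hand side of \eqref{flow} and put $v=\|V\|_2$. If \eqref{bc3} holds, then
\begin{equation}\label{weak}
\int V\varphi=\int\langle\nabla H,\nabla\varphi\rangle+\int_\partial qH\varphi-\int\big(|A^0|^2-\lambda\big)H\varphi\quad\text{for all }\varphi\in C^1(\Sigma).
\end{equation}
In the area-preserving case, where we require $\W>0$, the multiplier is thus given by
\begin{equation}\label{mult}
4\W\lambda=-\int|\nabla H|^2-\int_\partial qH^2+\int|A^0|^2H^2 .
\end{equation}
Both flows satisfy
\begin{equation}\label{diss}
\W'=-\tfrac12v^2,\qquad\Ar'=-\int HV,\qquad|\Ar'|\le2\sqrt{\W}\,v .
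\end{equation}

\begin{remark}[Scaling]\label{scaling}
If $f$, $M$, $t$ are replaced by $f/\varrho$, $M/\varrho$, $t/\varrho^4$, then $|A|$, $\lambda$, $v$ become $\varrho|A|$, $\varrho^2\lambda$, $\varrho^2v$. For $\varrho\le1$, the width of the tubular neighborhood of $M$ and the bounds on $A^M$ and its derivatives only improve. The constants in Sections~\ref{sec:interp}--\ref{sec:crit} depend on $M$ only through these data, so they are uniform in $\varrho\le1$.
\end{remark}

\subsection{Li--Yau inequalities}

For $x\in\R^3$ and $\sigma>0$, consider the conformal area of Li and Yau \cite{LY},
\[
\I_f(x,\sigma)=\int\frac{4\sigma^2}{(|f-x|^2+\sigma^2)^2}\dd\mu .
\]
It is invariant under simultaneous scaling of $f$, $x$ and $\sigma$. If $x$ has $k$ interior preimages and $l$ boundary preimages, then
\begin{equation}\label{density}
\lim_{\sigma\searrow0}\I_f(x,\sigma)=4\pi k+2\pi l .\qquad\text{Moreover,}\quad\mu\big(f^{-1}(B_\sigma(x))\big)\le\sigma^2\I_f(x,\sigma).
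\end{equation}

\begin{proposition}\label{liyau}
There is $C_M\ge0$ such that every immersion with \eqref{bc1} satisfies, for all $\sigma>0$,
\[
\I_f(x,\sigma)\le\W+C_M\Ll\quad(x\in M),\qquad\I_f(x,\sigma)\le2(\W+C_M\Ll)\quad(x\in\R^3).
\]
For a convex support one can take $C_M=0$. For $M=\Sp^2$ with $\xi(x)=-x$ one can take $C_M=1$.
\end{proposition}

The proof starts from a smooth form of Simon's monotonicity identity \cite{Sim93}. The general case uses the reflection of \cite{GJ}. The case of the ball, and the bound $\W\ge2\pi$ on convex supports, go back to \cite{Vol}. The new point is the estimate at points outside a convex body, where we use all mirror images of $x$ at once.

\begin{proof}
Put $a_x(y)=|y-x|^2+\sigma^2$ and $\phi_x=\log a_x(f)$. From $\Delta f=H\nu$ we get
\begin{equation}\label{lapl}
\Delta\phi_x=\frac{4\sigma^2}{a_x^2}+\Big(\frac H2+\frac{2\langle f-x,\nu\rangle}{a_x}\Big)^2-\frac{H^2}4 .
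\end{equation}
Integration gives
\begin{equation}\label{mono}
\I_f(x,\sigma)\le\W-\int_\partial\partial_\eta\phi_x,\qquad\text{where}\quad\partial_\eta\phi_x=\frac{2\langle y-x,\xi(y)\rangle}{a_x(y)}\ \text{ at }y=f .
\end{equation}

\textbf{Step 1: convex supports.} If $x\in\overline\Omega$, then $\partial_\eta\phi_x\ge0$ and we are done. For $x\notin\overline\Omega$ it suffices to prove
\begin{equation}\label{flux}
\int_\partial|\partial_\eta\phi_x|\le\W .
\end{equation}
Consider the compact set
\[
Z=\{z\in\R^3\mid|y-z|\le|y-x|\text{ for all }y\in\overline\Omega\}.
\]
For each $y\in M$ there is $z(y)\in Z$ with
\begin{equation}\label{mirror}
|y-z(y)|=|y-x|,\qquad\langle y-z(y),\xi(y)\rangle=|\langle y-x,\xi(y)\rangle| .
\end{equation}
Indeed, if $\langle y-x,\xi(y)\rangle\ge0$, take $z(y)=x$. Otherwise the plane $y+T_yM$ separates $x$ from $\Omega$, and we take the mirror image of $x$ in this plane.

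Suppose that \eqref{flux} fails. Then there are $\varepsilon>0$ and a smooth function $\beta<|\partial_\eta\phi_x|$ on $\partial\Sigma$ with $\int_\partial\beta=\W+\varepsilon\Ar$. This equality is the solvability condition for the Neumann problem
\[
\Delta\psi=\tfrac14H^2+\varepsilon\ \text{ in }\Sigma,\qquad\partial_\eta\psi=-\beta\ \text{ on }\partial\Sigma .
\]
Let $(p,z)$ maximize $\psi(p)+\phi_z(p)$ over $\Sigma\times Z$. By \eqref{lapl}, $\Delta(\psi+\phi_z)>0$, so $p\in\partial\Sigma$. Put $y=f(p)$. The definition of $Z$ and \eqref{mirror} give $\phi_z(p)\le\phi_{z(y)}(p)$, so $(p,z(y))$ is a maximum as well. But at $p$ we have
\[
\partial_\eta(\psi+\phi_{z(y)})=-\beta+|\partial_\eta\phi_x|>0 .
\]
Since $\eta$ points inwards, this is a contradiction.

\textbf{Step 2: general supports.} For $y,p\in M$ we have $|\langle y-p,\xi(y)\rangle|\le C|y-p|^2$. Hence $\partial_\eta\phi_x$ is uniformly bounded if $x\in M$. The same is true if $x$ lies outside a fixed tubular neighborhood. Inside it, write $x=p+s\xi(p)$ and set $x'=p-s\xi(p)$. Then $a_x,a_{x'}\ge\max\{s^2,\frac14|y-p|^2\}$ on $M$. Therefore
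\[
\tfrac12\partial_\eta(\phi_x+\phi_{x'})=\langle y-p,\xi(y)\rangle\Big(\frac1{a_x}+\frac1{a_{x'}}\Big)-\frac{4s^2\langle\xi(p),\xi(y)\rangle\langle y-p,\xi(p)\rangle}{a_xa_{x'}}
\]
is uniformly bounded. Now add \eqref{mono} for $x$ and for $x'$.

\textbf{Step 3: the ball.} Here $-\partial_\eta\phi_x=2(1-\langle x,y\rangle)/a_x(y)$, which is at most one if $|x|=1$. For general $x$, let $n=|x|^2+\sigma^2$. The same expression for the pair $(x/n,\sigma/n)$ equals $2(n-\langle x,y\rangle)/a_x(y)$. The two expressions add up to $2$, and we add \eqref{mono} for both pairs.
\end{proof}

\begin{definition}
For $w<4\pi$, let $\D_w$ be the set of smooth immersions $f\colon D\to\R^3$ with \eqref{bc1}, \eqref{bc3} and $\W(f)\le w$ such that, for all $\sigma>0$,
\begin{equation}\label{class}
\I_f(x,\sigma)\le w\quad(x\in M),\qquad\I_f(x,\sigma)\le2w\quad(x\in\R^3).
\end{equation}
\end{definition}

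By Proposition~\ref{liyau}, a disc with \eqref{bc1} and \eqref{bc3} lies in $\D_w$ as soon as $\W+C_M\Ll\le w$.

\begin{lemma}\label{basic}
Let $w<4\pi$. A disc with \eqref{bc1} and $\W\le w$ satisfies $\diam f(D)\le C(w)\Ll$. Every $f\in\D_w$ is an embedding whose interior lies in the component of $\R^3\setminus M$ into which $\xi$ points, and $\Ll+\Ar+\|A\|_2\le C(w)$.
\end{lemma}

\begin{proof}
If $x\in f(D)$ has distance $R>0$ from $f(\partial D)$, then \eqref{density} and \eqref{mono} give $4\pi\le w+2\Ll/R$. This bounds the diameter. For $f\in\D_w$, \eqref{density} and \eqref{class} show that $f$ is injective and that no interior point is mapped to $M$. They also bound $m$ in \eqref{length}. This bounds $\Ll$, then the diameter, then $\Ar$, and finally $\|A\|_2$ by \eqref{GB}.
\end{proof}

\section{Short-time existence and uniqueness}\label{sec:ste}

\subsection{Reformulation of the boundary conditions}

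We write surfaces as graphs $x\mapsto\Phi(x,u(x))$, where $\Phi(x,z)$ is a local diffeomorphism. Similar coordinates are used in \cite{DRSS}. Near the boundary, $x=(x_1,x_2)$ with $x_2\ge0$. We call $\Phi$ \emph{adapted} if
\[
\Phi\in M\quad\text{and}\quad\partial_2\Phi=\xi\circ\Phi\qquad\text{for }x_2=0 .
\]
An example is the \emph{Fermi chart} $\Gamma(x_1,z)+x_2\,\xi(\Gamma(x_1,z))$, where $\Gamma$ is a local parametrization of $M$.

Every smooth $\bar f$ with \eqref{bc1} has a global adapted map with $\Phi(\cdot,0)=\bar f$. To construct it, take normal collar coordinates of $\partial\Sigma$. Let $\Pi$ be the nearest point projection onto $M$, and define along $x_2=0$
\[
\Gamma=\Pi(\bar f+z\bar\nu),\qquad R_0=\Gamma-\bar f-z\bar\nu,\qquad R_1=\xi\circ\Gamma-\partial_2\bar f-z\partial_2\bar\nu .
\]
Then $R_0=O(z^2)$ and $R_1=O(z)$. Let $\zeta$ be a cutoff with small support which equals one near $0$. For small $|z|$, the map
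\begin{equation}\label{gauge}
\Phi(x,z)=\bar f(x)+z\bar\nu(x)+\zeta(x_2)\big(R_0(x_1,z)+x_2R_1(x_1,z)\big)
\end{equation}
is an adapted local diffeomorphism.

\begin{lemma}\label{graph}
For adapted $\Phi$, the system \eqref{flow}--\eqref{bc3} takes the form
\begin{equation}\label{ana}
\begin{cases}
\partial_tu+g^{ij}g^{kl}u_{ijkl}=b^{ijk}u_{ijk}+b_0+\lambda b_1,\\
u_2=0,\quad u_{222}=c^{ij}u_{ij}+c_0\qquad\text{for }x_2=0 .
\end{cases}
\end{equation}
Here $g^{ij},c^{ij},c_0$ are smooth functions of $(x,u,Du)$, and $b^{ijk},b_0,b_1$ are smooth functions of $(x,u,Du,D^2u)$. The complementing condition holds.
\end{lemma}

\begin{proof}
With $\omega=\langle\nu,\partial_z\Phi\rangle\neq0$, we have $\langle\partial_tf,\nu\rangle=\omega\partial_tu$ and
\begin{equation}\label{Hgraph}
H=a^{ij}(x,u,Du)u_{ij}+a_0(x,u,Du),\qquad a^{ij}=\omega g^{ij}.
\end{equation}
This gives the first line. For $x_2=0$, the vectors $\partial_1\Phi,\partial_z\Phi$ span $TM$, so \eqref{bc1} is equivalent to $u_2=0$. Then $u_{12}=u_{112}=0$, $g^{12}=0$ and $\eta=\partial_2$ on the boundary. There, $a^{11}$ and $a^{22}$ are even functions of $u_2$. Hence all terms of $\partial_2H$ which are quadratic in $D^2u$ vanish, and \eqref{bc3} has the stated form. Finally, freeze the coefficients at a boundary point. A decaying solution of the homogeneous half-line problem with $u_2=u_{222}=0$ extends evenly to a solution on the line, which vanishes by the Fourier transform.
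\end{proof}

\subsection{Existence, uniqueness and smoothing}

Fix $\alpha\in(0,1)$ and write $\Cp^\beta=C^{\beta/4,\beta}$ for the parabolic H\"older spaces.

\begin{proposition}\label{ste}
Let $f_0$ be smooth with \eqref{bc1} and \eqref{bc3}, and with $\W(f_0)>0$ in the area-preserving case. Then \eqref{flow}--\eqref{bc3} has a short-time solution of class $\Cp^{4+\alpha}$ which starts at $f_0$ and is smooth for $t>0$. It is unique up to reparametrization.
\end{proposition}

\begin{proof}
Use \eqref{gauge} with $\bar f=f_0$, and express $\lambda$ by \eqref{mult}. Let $\tilde u$ lie in a ball of $\Cp^{4+\alpha}([0,T]\times\Sigma)$, with $\tilde u(0)=0$. Freeze the fourth-order coefficients in \eqref{ana} at $u=0$, move the difference to the right, and evaluate all right-hand sides at $\tilde u$. The resulting linear problem has a unique solution $u\in\Cp^{4+\alpha}$ with $u(0)=0$ by \cite[Theorem~4.9]{Sol}. Its only compatibility conditions are the boundary conditions for $f_0$.

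Functions vanishing at $t=0$ satisfy $\|\cdot\|_{\Cp^{3+\alpha}}\le CT^{\kappa}\|\cdot\|_{\Cp^{4+\alpha}}$ for some $\kappa>0$. The coefficients $g^{ij}$ and the right-hand side of the equation, including $\lambda$, are locally Lipschitz maps from $\Cp^{3+\alpha}$ to $\Cp^\alpha$. The right-hand side of the boundary condition is locally Lipschitz from $\Cp^{3+\alpha}$ to $\Cp^{1+\alpha}$. So $\tilde u\mapsto u$ is a contraction of a large ball if $T$ is small. Every solution is a graph for a short time, which gives uniqueness. If $u\in\Cp^{k+\alpha}$ for $t>0$ and some $k\ge4$, then $\lambda\in\Cp^{k-3+\alpha}$, and the linear theory with a cutoff in time gives $u\in\Cp^{k+1+\alpha}$.
\end{proof}

\begin{remark}
Condition \eqref{bc3} does not restrict the shape of $f_0$. If $\bar f$ satisfies only \eqref{bc1}, the graphs of $\frac16x_2^3\,\zeta(x_2/\delta)\,c_0((x_1,0),0,0)$ satisfy both conditions and tend to $\bar f$ in $C^2$ as $\delta\searrow0$.
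\end{remark}

\section{Analysis of the long-time behavior}\label{sec:long}

\subsection{Interpolation and elliptic estimates}\label{sec:interp}

\begin{lemma}\label{patch}
Let $f$ satisfy \eqref{bc1} and $|A|\le1$. Then $\Sigma$ is covered by patches of uniform size in which $f$ is a graph with $\|u\|_{C^2}\le C$, either over a square in Euclidean coordinates or over a half-square in a Fermi chart. The concentric patches of one quarter of the size still cover $\Sigma$. For all $\varphi$,
\begin{equation}\label{sob}
\int_\partial|\varphi|+\|\varphi\|_2\le C\|\varphi\|_{1,1},\qquad\|\varphi\|_4^2\le C\|\varphi\|_2\|\varphi\|_{1,2},\qquad\|\varphi\|_\infty\le C\|\varphi\|_{2,2}.
\end{equation}
If $\varphi$ is smooth and $\partial_\eta\varphi=q\varphi$, then
\begin{equation}\label{ell}
\|\varphi\|_{1,2}^2\le C\|\varphi\|_2\|\varphi\|_{2,2},\qquad\|\varphi\|_{2,2}\le C\big(\|\Delta\varphi\|_2+\|\varphi\|_2\big).
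\end{equation}
The constants do not depend on the area of $f$.
\end{lemma}

\begin{proof}
For $p\in\partial\Sigma$, take the Fermi chart $\Phi$ for which $\Gamma$ is the graph parametrization of $M$ over $T_{f(p)}M$ with axes $\tau(p)$ and $\nu(p)$. On an intrinsic ball of uniform radius about $p$, the immersion $\Phi^{-1}\circ f$ has bounded curvature and almost horizontal tangent planes. Its projection to the $x$-plane is therefore a local diffeomorphism which almost preserves lengths. It maps $\partial\Sigma$ into $\{x_2=0\}$ and $\eta$ to $e_2$. Lift a segment of $\{x_2=0\}$ along $\partial\Sigma$, and then lift the segments which issue from it in direction $e_2$. These lifts cannot return to $\partial\Sigma$, because $x_2>0$ on them. This gives the boundary patches. The same argument gives interior patches at the remaining points.

The trace estimate follows from the divergence theorem for $|\varphi|X$, where $X$ extends $\xi$. The $L^2$-estimate is then the Michael--Simon inequality \cite{MS} with boundary term, $\|\varphi\|_2\le C\big(\int(|\nabla\varphi|+|H\varphi|)+\int_\partial|\varphi|\big)$. Applied to $\varphi^2$, it gives the $L^4$-estimate. The $L^\infty$-estimate holds in each patch.

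The first part of \eqref{ell} follows from $\|\nabla\varphi\|_2^2=-\int\varphi\Delta\varphi-\int_\partial q\varphi^2$ and the trace estimate. For the second part we use Reilly's formula
\[
\int\big((\Delta\varphi)^2-|\nabla^2\varphi|^2-K|\nabla\varphi|^2\big)=\int_\partial\big(2\,\partial_\tau\varphi\,\partial_\tau(\partial_\eta\varphi)+k_g|\nabla\varphi|^2\big).
\]
As $q$, $\partial_\tau q$ and $k_g$ are bounded, the boundary integral is bounded by $C\|\varphi\|_{1,2}\|\varphi\|_{2,2}$. It can be absorbed by the first part and Young's inequality.
\end{proof}

\begin{lemma}\label{elliptic}
Let $f$ satisfy \eqref{bc1}, \eqref{bc3}, $|A|\le1$ and $\W\le\Lambda$, and let $\lambda\in\R$. Then
\begin{equation}\label{H22}
\|H\|_{2,2}\le C(\Lambda)\big(1+|\lambda|+v\big).
\end{equation}
If also $|\lambda|+v\le\Lambda$, then $\|u\|_{W^{4,2}}\le C(\Lambda)$ on slightly smaller patches.
\end{lemma}

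\begin{proof}
Estimate \eqref{H22} is \eqref{ell} for $\varphi=H$. Next, view \eqref{Hgraph} as a linear elliptic equation for $u$ with boundary condition $u_2=0$. Its coefficients are Lipschitz and $H$ is bounded in $W^{1,4}$, so $u$ is locally bounded in $W^{3,4}$. The coefficients are then bounded in $W^{2,4}$, and \eqref{H22} gives the bound in $W^{4,2}$.
\end{proof}

\subsection{An energy estimate for the normal speed}

\begin{proposition}\label{energy}
Consider a flow with $\W\le\Lambda$. At each time $t>0$ at which $|A|\le1$,
\begin{equation}\label{en}
\frac{\mathrm d}{\mathrm dt}v^2+c\|V\|_{2,2}^2\le C(\Lambda)\big(1+\lambda^2+v^2\big)v^2 .
\end{equation}
At every time $t>0$, estimate \eqref{key1} holds with $C=C(\Lambda)$.
\end{proposition}

\begin{proof}
Parametrize the flow such that $\partial_tf=V\nu$, and let $P=\partial_tH=\Delta V+|A|^2V$. We differentiate \eqref{weak} in time with $\varphi$ fixed, and afterwards put $\varphi=V$. The term $\lambda'\int HV$ vanishes for both flows. By \eqref{robin}, the terms of highest order combine to
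\[
\int\langle\nabla P,\nabla V\rangle+\int_\partial qPV=-\int P\Delta V .
\]
With \eqref{evol} we obtain
\begin{align*}
\frac12\frac{\mathrm d}{\mathrm dt}v^2={}&-\int P\Delta V+\frac12\int HV^3+2\int VA^0(\nabla H,\nabla V)+\int_\partial\big(\partial_tq-qVA(\tau,\tau)\big)HV\\
&-\int HV\,\partial_t|A^0|^2-\int\big(|A^0|^2-\lambda\big)(P-H^2V)V .
\end{align*}
Let $N=\|V\|_{2,2}$. By \eqref{ell}, the first term is at most $-cN^2+CvN$. The second is at most $Cv^2N$. By \eqref{sob}, \eqref{ell} and \eqref{H22}, the third is at most
\[
C\|\nabla H\|_2\|V\|_4\|\nabla V\|_4\le C\big(1+|\lambda|+v\big)vN .
\]
Since $|\partial_tq|\le C(|V|+|\nabla V|)$, the trace estimate bounds the boundary term by $C(\|V\|_{1,2}^2+vN)\le CvN$. The second line is at most $C(1+|\lambda|)vN$. Young's inequality gives \eqref{en}. Rescaling with $\varrho=\min\{1,\|A\|_\infty^{-1}\}$ gives \eqref{key1}.
\end{proof}

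We use \eqref{key1} as follows. Suppose that $(v^2)'\le C(\sigma^{-1}+v^2)v^2$ on $(t-\sigma,t]$. Since $\int_0^Tv^2\le2\W(f_0)$, Gronwall's inequality gives $v(t)^2\le C'v(s)^2$ for all $s$ in this interval. Averaging over $s$, we get
\begin{equation}\label{gron}
\sigma\,v(t)^2\le C'\int_{t-\sigma}^tv^2\dd s .
\end{equation}

\subsection{A criterion for global existence and convergence}\label{sec:crit}

We use the standard compactness of immersions with uniform graph patches \cite{Lan}, in its pointed form. Suppose that the graph functions of a sequence $f_j$ are bounded in $C^{k,\alpha}$ with $k\ge2$, and that $f_j(p_j)$ is bounded. The patches then form atlases with metric coefficients bounded in $C^{k-1,\alpha}$. Hence the convergence theorem for manifolds with boundary \cite[Section~3]{AKKLT} and the Arzel\`a--Ascoli theorem apply. A subsequence converges in $C^k_{\rm loc}$ to an immersion of a complete connected surface $\hat\Sigma$, after composition with embeddings into $\Sigma$ of an exhaustion of $\hat\Sigma$. These embeddings map boundary to boundary, and their images eventually contain each intrinsic ball of fixed radius about $p_j$. The limit is compact exactly if the areas stay bounded, and then $\hat\Sigma$ is diffeomorphic to $\Sigma$.

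\begin{proposition}\label{criterion}
Consider a flow and $0<T'\le T$. Suppose that
\begin{equation}\label{hyp}
\W+\Ar\le\Lambda,\qquad\|A\|_\infty^2+|\lambda|\le\Lambda(1+v)\qquad\text{on }(0,T'),
\end{equation}
and that $\W\ge\Lambda^{-1}$ in the area-preserving case. Then the following hold.
\begin{enumerate}[(i)]
\item $\|\nabla^kA\|_\infty\le C(k,\sigma,\Lambda)$ on $[\sigma,T')$, for all $k\ge0$ and $\sigma>0$.
\item If $T'<\infty$, then $T'<T$.
\item If $T'=\infty$, every sequence $t_j\nearrow\infty$ has a subsequence along which the flow converges smoothly to an immersion with \eqref{bc1}, \eqref{bc3} and $V=0$. If $M$ is analytic, the whole flow converges.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{key1} and \eqref{hyp}, we have $(v^2)'\le C(1+v^2)v^2$. So \eqref{gron} bounds $v$ on $[\sigma/2,T')$, and \eqref{hyp} then bounds $A$ and $\lambda$. After a fixed dilation, Lemma~\ref{higher} gives (i).

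Suppose that $T'=T<\infty$, and let $\partial_tf=V\nu$ near $T$. By (i), all covariant derivatives of $A$ and $V$ are bounded. Integrating \eqref{evol} as in \cite{KS02} shows that $f(t)$ converges smoothly to an immersion $f(T)$ with \eqref{bc1} and \eqref{bc3}. Restart the flow there. Over $f(T)$, the two pieces form one $\Cp^{4+\alpha}$-solution of \eqref{ana}, which is smooth. This contradicts maximality and proves (ii).

If $T'=\infty$, then \eqref{gron} with $\sigma=1$ gives $v(t)\to0$. Subconvergence follows from (i) and compactness. Full convergence is Lemma~\ref{loja}.
\end{proof}

\subsection{Blow-up and the curvature estimate for discs}

\begin{proposition}\label{blowup}
Let $f_j\colon\Sigma\to\R^3$ satisfy \eqref{bc1}, \eqref{bc3} and $\|A_j\|_2\le\Lambda$. Let $p_j\in\Sigma$, $\lambda_j\in\R$ and $\varrho_j\searrow0$ with
\[
\varrho_j\|A_j\|_\infty\le1,\qquad\varrho_j^2\big(|\lambda_j|+v_j\big)\to0 .
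\]
\begin{enumerate}[(i)]
\item A subsequence of $(f_j-f_j(p_j))/\varrho_j$, based at $p_j$, converges in $C^2_{\rm loc}$ to a smooth complete Willmore immersion $\hat f\colon\hat\Sigma\to\R^3$ with $\int|\hat A|^2<\infty$. If $\partial\hat\Sigma\ne\emptyset$, then $\hat f$ meets a plane $P$ orthogonally along its boundary, and reflection in $P$ extends it to a smooth Willmore immersion.
\item If $f_j\in\D_w$ for a fixed $w<4\pi$, then $\hat f$ is an embedding onto a plane, a half-plane or a half-sphere.
\end{enumerate}
\end{proposition}

For (ii) we need the removability theorem of Kuwert and Sch\"atzle \cite[Sections~4 and~5]{KS04}. Let $S\subseteq\R^3$ be a properly embedded noncompact Willmore surface without boundary such that
\begin{equation}\label{KShyp}
\int_S|A|^2<\infty,\qquad\Theta:=\liminf_{R\to\infty}\frac{\mathcal H^2(S\cap B_R)}{\pi R^2}<2 .
\end{equation}
Then the image of $S$ under an inversion centered off $S$, together with the center, is a smooth closed embedded Willmore surface.

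\begin{proof}
(i) By Lemma~\ref{elliptic}, the graph functions of the rescaled immersions are bounded in $W^{4,2}\subseteq C^{2,\alpha}$. So a limit exists. If it has boundary, the rescaled supports converge locally smoothly to a plane $P$, and the Fermi charts converge to Euclidean ones. Passing to the limit in \eqref{weak} gives
\[
\int\langle\nabla\hat H,\nabla\varphi\rangle=\int|\hat A^0|^2\hat H\varphi
\]
for all compactly supported $\varphi$, which need not vanish on $\partial\hat\Sigma$. In a boundary patch $u_2=0$, so the even extension of $u$ is of class $C^{2,\alpha}$. Its mean curvature is a weak $W^{1,2}$-solution of $\Delta H+|A^0|^2H=0$ across the boundary, cf.\ \cite{KL}. Schauder theory, applied in turn to this equation and to \eqref{Hgraph}, gives smoothness in all patches.

(ii) By Fatou's lemma, $\hat f$ satisfies the second inequality in \eqref{class}. If it has boundary, it also satisfies the first one, with $P$ in place of $M$. By \eqref{density}, $\hat f$ is injective, and in the boundary case its interior lies strictly on one side of $P$. Let $S$ be the image of $\hat f$, together with its mirror image in the boundary case. Then $S$ is injectively immersed, and $\I_S(x,\sigma)\le2w$ for all $\sigma$ and some fixed $x$. Hence $S$ has locally finite area. Being complete with bounded curvature, it is properly embedded. Moreover,
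\[
4\pi\Theta\le\liminf_{\sigma\to\infty}\I_S(x,\sigma)\le2w<8\pi .
\]
Each compact part of $S$ embeds into the double of $D$, which is a sphere. So $S$ has genus zero.

If $S$ is noncompact, then \eqref{KShyp} holds and an inversion turns $S$ into an embedded Willmore sphere. This sphere is round by \cite{Bry}, so $S$ is a plane. If $S$ is compact, it is round for the same reason. In that case $\hat\Sigma$ is a disc, and $\hat f$ is a half-sphere.
\end{proof}

Part (i) describes finite-time singularities for all supports and topological types.

\begin{corollary}
If an unconstrained flow has $T<\infty$, then suitable rescalings of $f(t_j)$, for some $t_j\nearrow T$, converge to a nonflat Willmore immersion as in Proposition~\ref{blowup}(i).
\end{corollary}

\begin{proof}
By \eqref{diss}, \eqref{length} and \eqref{GB}, the quantities $\Ar$, $\Ll$ and $\|A\|_2$ are bounded on $[0,T)$. By Proposition~\ref{criterion}(ii), there are $t_j\nearrow T$ with $\|A\|_\infty^2/(1+v)\to\infty$. Take $\varrho_j=\|A(t_j)\|_\infty^{-1}$ and a point $p_j$ of maximal curvature.
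\end{proof}

\begin{theorem}\label{curv}
For $w<4\pi$, estimate \eqref{key2} holds for all $f\in\D_w$ and all $\lambda\in\R$, with $C=C(w)$.
\end{theorem}

\begin{proof}
Otherwise there are $f_j\in\D_w$ and $\lambda_j$ such that $\varrho_j=\|A_j\|_\infty^{-1}$ satisfies $\varrho_j^2(\Ar_j^{-1}+|\lambda_j|+v_j)\to0$. By Lemma~\ref{basic}, $\varrho_j\to0$ and $\|A_j\|_2$ is bounded. Apply Proposition~\ref{blowup} at points of maximal curvature. The limit is not flat, and it is not compact because $\Ar_j/\varrho_j^2\to\infty$. This contradicts part (ii).
\end{proof}

\subsection{Collapse of small discs}

In this subsection $\lambda=0$, and we write $r=(\Ar/2\pi)^{1/2}$.

\begin{lemma}\label{hemi}
Let $f_j\in\D_w$ with $r_j\to0$ and $r_j^2v_j\to0$. Then, after translations, a subsequence of $f_j/r_j$ converges in $C^2$ to a half-sphere of radius one.
\end{lemma}

\begin{proof}
By Theorem~\ref{curv}, Proposition~\ref{blowup} applies with $\varrho_j=cr_j$. The limit is compact, so it is a half-sphere. Its radius is determined by the area.
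\end{proof}

The next estimates hold for all small discs in $\D_w$, whether or not they are close to a half-sphere.

\begin{proposition}\label{small}
For $w<4\pi$ and $\varepsilon>0$ there are $r_\varepsilon,C_\varepsilon>0$ such that, for all $f\in\D_w$ with $r\le r_\varepsilon$ and all $y\in f(\partial D)$,
\begin{align}
\Big|\frac{3r}{4\pi}\int HV-3H^M(y)\Big|&\le\varepsilon+C_\varepsilon r^3v^2,\label{small1}\\
\big|\W-2\pi-\pi H^M(y)r\big|&\le\varepsilon r+C_\varepsilon r^4v^2.\label{small2}
\end{align}
\end{proposition}

\begin{proof}
Suppose that one of the inequalities fails for a sequence $f_j,y_j$ with $r_j\to0$ and $C_\varepsilon=j$. We omit the index. If \eqref{small1} fails, then $|\int HV|\le Cv$ gives $jr^4v^2\le Cr+Cr^2v$. If \eqref{small2} fails, then $jr^4v^2\le C$. In both cases $\tilde v:=r^2v\to0$. By Lemma~\ref{hemi}, we may assume that $\tilde f=(f-y)/r$ converges in $C^2$ to a unit half-sphere.

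For the rest of the proof, $H$, $A^0$, $K$, $k_g$, $q$ and all norms refer to $\tilde f$. Thus $H^2\to4$, $K\to1$ and $A^0\to0$ uniformly, and the Poincar\'e and trace constants are uniform. The second fundamental form of the rescaled support and its derivative are $O(r)$.

\textbf{Step 1.} We claim that
\begin{equation}\label{coerc}
\|\nabla H\|_2+\|A^0\|_2\le C(r+\tilde v).
\end{equation}
Testing \eqref{weak} with $H$ minus its mean value gives
\begin{equation}\label{coerc1}
\|\nabla H\|_2\le C\big(\tilde v+r+\|A^0\|_\infty\|A^0\|_2\big).
\end{equation}
To estimate $A^0$, take an oriented orthonormal frame with $\nabla e_1=\vartheta\otimes e_2$. Put $a=A^0(e_1,e_1)$ and $b=A^0(e_1,e_2)$. The corresponding components of $\nabla A^0$ are the one-forms $\gamma_1=\mathrm da-2b\vartheta$ and $\gamma_2=\mathrm db+2a\vartheta$. The form $a\gamma_2-b\gamma_1$ does not depend on the frame. Using $\mathrm d\vartheta=-K\dd\mu$, we compute
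\[
\mathrm d(a\gamma_2-b\gamma_1)=2\gamma_1\wedge\gamma_2-K|A^0|^2\dd\mu=\big(|\Div A^0|^2-\tfrac12|\nabla A^0|^2-K|A^0|^2\big)\dd\mu .
\]
The Codazzi equation gives $\Div A^0=\frac12\nabla H$. With the frame $(\tau,\eta)$ on the boundary, Stokes' theorem yields
\[
\int\big(\tfrac12|\nabla A^0|^2+K|A^0|^2\big)=\tfrac14\int|\nabla H|^2-\int_\partial\big(2a\,\partial_\tau b+k_g|A^0|^2\big).
\]
By \eqref{bdry}, $\partial_\tau b$ and $k_g$ are $O(r)$. So the boundary integral is bounded by $Cr\|A^0\|_{1,2}$, and $\|A^0\|_{1,2}\le C(\|\nabla H\|_2+r)$. Together with \eqref{coerc1} and $\|A^0\|_\infty\to0$, this proves \eqref{coerc}.

\textbf{Step 2.} In the limit, $\nu$ and $\tau$ each run once through the unit circle of the tangent plane of the support. The integral of a quadratic form over this circle is $\pi$ times its trace. So \eqref{weak} with $\varphi=H$, \eqref{GB} and \eqref{coerc} give
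\begin{align*}
\int H\tilde V&=\int_\partial qH^2+O(r^2+\tilde v^2)=4\pi H^M(y)r+o(r)+O(\tilde v^2),\\
\W-2\pi&=\pi H^M(y)r+o(r)+O(\tilde v^2).
\end{align*}
The left-hand side of the first line is $r^2$ times the integral of $HV$ for $f$. Hence \eqref{small1} and \eqref{small2} both hold for large $j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{local}]
By \eqref{diss}, $(r^3)'=-\frac{3r}{4\pi}\int HV$. The barycenter $\bar x=\Ar^{-1}\int f$ satisfies
\begin{equation}\label{bary}
\bar x'=\Ar^{-1}\int V\big(\nu-H(f-\bar x)\big).
\end{equation}

\textbf{Step 1.} \emph{The flow contracts to a point in finite time.}

Fix $w'\in(w,4\pi)$, and $R,h_0>0$ such that $H^M\ge h_0$ on $M\cap B_R(p)$. By \eqref{length}, Proposition~\ref{liyau} and Lemma~\ref{basic}, there is $r_1>0$ with the following property. Whenever $r(t)\le r_1$, the disc $f(t)$ lies in $\D_{w'}$, has diameter at most $Cr\le R/4$, and satisfies \eqref{small1} with $\varepsilon=h_0$. At time zero, \eqref{div} with $X=x-p$ and \eqref{length} give $\Ar\le C\delta(\Ar+\sqrt\Ar)$. So $r(0)\le C\delta$ for small $\delta$.

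As long as $r\le r_1$ and $|\bar x-p|\le R/2$, we have
\[
(r^3)'\le-2h_0+C_0r^3v^2,\qquad|\bar x'|\le Cv/r .
\]
The function $E(t)=\exp(-C_0\int_0^tv^2)$ lies between $e^{-2C_0w}$ and $1$. It follows that $(Er^3)'\le-c$, and thus $(E^{1/3}r)'\le-cr^{-2}$. Therefore
\[
r(t)\le C\delta,\qquad t\le C\delta^3,\qquad\int_0^tr^{-2}\le C\delta,\qquad\int_0^t|\bar x'|\le C\Big(\int_0^tv^2\int_0^tr^{-2}\Big)^{1/2}\le C\sqrt\delta .
\]
For small $\delta$, the two conditions thus persist on $[0,T)$. Hence $T<\infty$, and $\bar x(t)$ converges to a point $p_*$. If $\inf r>0$, then Theorem~\ref{curv} gives \eqref{hyp} on $(0,T)$, which contradicts Proposition~\ref{criterion}(ii). As $Er^3$ decreases, we conclude that $r\to0$. So $f(t)\to p_*$ uniformly, $p_*\in M$, and $h:=H^M(p_*)>0$.

\textbf{Step 2.} \emph{With $\bar r=(3h(T-t))^{1/3}$, we have $r/\bar r\to1$.}

Given $\varepsilon>0$, integrate \eqref{small1} from $t$ to $T$, and use that $r(s)\le Cr(t)$ for $s\ge t$. For $t$ close to $T$ this gives
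\[
|r(t)^3-3h(T-t)|\le2\varepsilon(T-t)+C_\varepsilon r(t)^3\int_t^Tv^2 .
\]
The last integral tends to zero, and the claim follows. Since $\bar r'=-h\bar r^{-2}$, we also get
\begin{equation}\label{intr}
\int_t^Tr^{-2}=\big(h^{-1}+o(1)\big)r(t).
\end{equation}

\textbf{Step 3.} \emph{The shape becomes round.}

As $r^4=o(T-t)$, the function $r$ is comparable to $r(t)$ on $[t-r(t)^4,t+r(t)^4]$. By \eqref{key1} and \eqref{key2}, we may use \eqref{gron} with $\sigma=r(t)^4$. It gives $r^2v\to0$. Let $\xi_*=\xi(p_*)$ and $\Sp^2_+=\{x\in\Sp^2\mid\langle x,\xi_*\rangle\ge0\}$. By Lemma~\ref{hemi},
\begin{equation}\label{shape}
(f-\bar x)/r\to\Sp^2_+-\tfrac12\xi_* ,
\end{equation}
because this is the only unit half-sphere with barycenter $0$ and inner conormal $\xi_*$. The convergence is smooth by Proposition~\ref{criterion}(i), applied to the flow on the above interval rescaled by $r(t)$. In particular,
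\[
e(t):=\W(f(t))-2\pi=\frac12\int_t^Tv^2 .
\]

\textbf{Step 4.} \emph{To leading order, all energy is dissipated by shrinking.}

Fix $\varepsilon>0$ and let $G=e-(\pi h+3\varepsilon)\bar r$. If $t$ is close to $T$ and $G(t)\ge0$, then \eqref{small2} gives $C_\varepsilon r^4v^2\ge\varepsilon\bar r$. At such times
\[
G'\le-c\bar r^{-3}+C\bar r^{-2}\le-\frac{c'}{T-t}.
\]
The right-hand side is not integrable, so $G$ becomes negative and stays negative. Hence
\begin{equation}\label{upper}
\int_t^Tv^2\le\big(2\pi h+o(1)\big)r(t).
\end{equation}
Let $V^\perp$ be the part of $V$ which is $L^2$-orthogonal to $H$, so that $v^2=\|V^\perp\|_2^2+(\Ar')^2/(4\W)$. Since $\Ar'/r=4\pi r'$, the Cauchy--Schwarz inequality and \eqref{intr} give
\[
\int_t^T(\Ar')^2\ge\frac{(4\pi r(t))^2}{\int_t^Tr^{-2}}=\big(16\pi^2h+o(1)\big)r(t).
\]
As $4\W\to8\pi$, comparison with \eqref{upper} shows that $\int_t^T\|V^\perp\|_2^2=o(r(t))$.

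\textbf{Step 5.} \emph{The half-sphere is centered at $p_*$.}

Let $z=\bar x-\frac r2\xi_*$. By \eqref{bary},
\[
z'=\Ar^{-1}\int VF,\qquad F=\nu-H(f-\bar x)+\tfrac r4H\xi_* .
\]
We have $\|F\|_2\le Cr$. On an exact half-sphere of radius $r$ with inner conormal $\xi_*$, the three terms of $\int HF$ are $-2\pi r\xi_*$, $0$ and $2\pi r\xi_*$. So \eqref{shape} gives $\int HF=o(r)$. Splitting $V$ as in Step~4, we find
\[
|z'|\le\big(C\|V^\perp\|_2+o(1)v\big)/r .
\]
By Step~4, \eqref{intr} and the Cauchy--Schwarz inequality, $|z(t)-p_*|\le\int_t^T|z'|=o(r(t))$. Together with \eqref{shape} and Step~2, this shows that $(f-p_*)/\bar r\to\Sp^2_+$.
\end{proof}

\subsection{The unconstrained flow on convex supports}

\begin{lemma}\label{nocrit}
Let $M=\Sp^2$ and $\xi(x)=x$. There is no Willmore disc with \eqref{bc1}, \eqref{bc3} and $\W\le4\pi$.
\end{lemma}

\begin{proof}
Suppose that $f$ is such a disc. Here \eqref{GB} reads $\W=2\pi+\Ll+\frac12\int|A^0|^2$. For $n\in\R^3$, the conformal field $\frac12(1+|x|^2)n-\langle n,x\rangle x$ is tangent to $\Sp^2$ and stretches lengths at the rate $-\langle n,x\rangle$. Its local flow preserves \eqref{bc1} and $\int|A^0|^2$. By \eqref{firstvar}, the variation of $\Ll$ therefore vanishes. This means that $\int_\partial f=0$.

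On the other hand, $f(\partial D)$ lies in an open hemisphere. If $\Ll<2\pi$, this is true for every closed spherical curve \cite{Hor}. Otherwise $A^0\equiv0$. Since $\W>0$, the disc then lies in a round sphere orthogonal to $\Sp^2$, and such a sphere meets $\Sp^2$ in a small circle. In both cases $\int_\partial f\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $w=\W(f_0)<4\pi$. By Proposition~\ref{liyau} and \eqref{diss}, $f(t)\in\D_w$ for all $t$. Lemma~\ref{basic} gives embeddedness, disjointness from $\overline\Omega$ and an upper bound on the area.

If $\inf_t\Ar>0$, then Theorem~\ref{curv} gives \eqref{hyp} on $(0,T)$. Proposition~\ref{criterion} yields (a), and the limits are embedded because they lie in $\D_w$. If $\inf_t\Ar=0$, then by \eqref{length} and Lemma~\ref{basic} there are times $t_j$ and a point $p\in M$ with $f(t_j)\to p$ uniformly. Theorem~\ref{local} applies to the flow starting at $f(t_j)$ for large $j$ and yields (b).

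For a ball, Lemma~\ref{nocrit} excludes (a). It also shows that a datum with $\W(f_0)=4\pi$ is not stationary, so that $\W<4\pi$ for $t>0$.
\end{proof}

\begin{remark}\label{both}
Alternative (a) occurs at every energy in $(2\pi,4\pi)$ for suitable $M$. Take a convex support with $H^M>0$ which contains a band of a circular cone with half-angle $\theta$. Consider a sphere about the vertex which cuts this band. Its part outside the cone has $A^0=0$ and $q=0$, so it is a stationary disc, with energy $2\pi(1+\cos\theta)$.

If $A^M>0$, there is $w_M>2\pi$ such that (b) holds whenever $\W(f_0)<w_M$. Indeed, for $\W(f_0)\le3\pi$, \eqref{GB} and Lemma~\ref{basic} give $\diam f_0(D)\le C(\W(f_0)-2\pi)$. Now use Theorem~\ref{local} and the compactness of $M$.
\end{remark}

\subsection{The Lagrange multiplier and the area-preserving flow}

In \cite{DS}, the multiplier is controlled by keeping the curve away from straight segments. Here we have to keep the surface away from stationary varifolds.

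\begin{lemma}\label{lambda}
Let $(M,\xi)$ be a convex support, $w<4\pi$ and $a>0$. Then $|\lambda|\le C(w,a)(1+v)$ for all $f\in\D_w$ of area $a$ and all $\lambda\in\R$.
\end{lemma}

\begin{proof}
Call $X\in C_c^\infty(\R^3,\R^3)$ admissible if its flow preserves $M$ and the normal direction along $M$. Fields supported away from $M$ are admissible. So is any tangent field of $M$, extended independently of $s$ in the coordinates $(y,s)\mapsto y+s\xi(y)$ and then cut off. The variation of $\W$ along $X$ is at most $C\int(|DX||A|^2+|D^2X||A|)$ in absolute value. By \eqref{firstvar}, \eqref{div} and Lemma~\ref{basic}, every admissible $X$ thus satisfies
\[
|\lambda|\,\Big|\int\Div_fX\Big|\le C(X,w)(1+v).
\]
If the claim fails, there are $f_j\in\D_w$ of area $a$ with $\int\Div_{f_j}X\to0$ for every admissible $X$. They lie in a compact subset of $\R^3\setminus\Omega$, and $\int|H_j|+\Ll_j$ is bounded. By Allard's compactness theorem \cite[\S42]{SimGMT}, a subsequence converges to an integral varifold of mass $a$ which is stationary for all admissible fields.

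The limit is stationary in $\R^3\setminus\overline\Omega$. By the convex hull property \cite[\S19]{SimGMT}, its support lies in $\overline\Omega$, and hence in $M$. So its weight is $\theta\,\mathcal H^2|_M$ for an integer-valued function $\theta$, and $\int_M\theta\Div_MY=0$ for all tangent fields $Y$. Thus $\theta$ is a constant, and $\theta\ge1$ because $a>0$. But \eqref{class} passes to the limit, and letting $\sigma\searrow0$ gives $4\pi\theta\le w$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{area}]
The flow stays in $\D_w$ with $w=\W(f_0)$, and $\W\ge2\pi$ by \eqref{GB}. Lemma~\ref{lambda} and Theorem~\ref{curv} give \eqref{hyp}. Proposition~\ref{criterion} and Lemma~\ref{basic} then prove everything except optimality.

For optimality we adapt the example of \cite{Bla09}. Let $\Omega\subseteq\{x_3<0\}$ be a smooth convex body of revolution whose boundary contains the unit disc of $\{x_3=0\}$. Let $\rho$ denote the distance from the axis. Take the half-catenoid $x_3=s\operatorname{arcosh}(\rho/s)$ for $s\le\rho\le\delta$. On $\delta\le\rho\le2\delta$, interpolate with a cutoff to the graph $x_3=\sqrt{1-\rho^2}-1$, and then follow this sphere to its south pole. If $s$ is sufficiently small in terms of $\delta$, the resulting disc has $\W\le4\pi+C\delta^2$. It satisfies \eqref{bc1} and \eqref{bc3}. Scale it to have small area.

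By uniqueness, its area-preserving flow is rotationally symmetric. By \eqref{length}, the boundary circle stays inside the flat face. The tangent angle of the profile curve runs from $\frac\pi2$ to $-\pi$, and by continuity this remains true along the flow. So $\nu$ always takes both values $\pm e_3$. Suppose that $T=\infty$ and that the flow subconverges to a critical disc. Scale invariance of $\W$ forces $\lambda=0$ for the limit. By reflection we obtain a Willmore sphere with energy below $16\pi$, which is round. So the limit is a half-sphere on $\{x_3=0\}$, and its normal omits one of $\pm e_3$. This is a contradiction.
\end{proof}

\subsection{Convergence to equatorial discs in the ball}

\begin{proof}[Proof of Theorem~\ref{ball}]
We may assume that $\ell>2\pi$. Fix $w\in(\ell,4\pi)$. As long as $\W+\Ll\le w$, Proposition~\ref{liyau} gives $f(t)\in\D_w$, and so $f(t)$ lies in the closed unit ball. Then \eqref{div} with $X=x$ gives $|\Ll-2\Ar|\le2\sqrt{\W\Ar}\le C\sqrt\varepsilon$. Since $\W+\Ll\ge2\pi$ by \eqref{GB}, we have $\Ar\ge1$ for small $\varepsilon$. By \eqref{diss}, $|\Ar(t)-\Ar(0)|\le4\varepsilon$ for $t\le2$. Hence $\W+\Ll\le\ell+C\sqrt\varepsilon<w$, and by continuity this holds for all $t<\min\{2,T\}$.

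By Theorem~\ref{curv}, \eqref{hyp} holds on this interval with $\Lambda=\Lambda(w)$. So $T>2$, and all $\nabla^kA$ are bounded on $[1,2]$, uniformly in $f_0$ and $\varepsilon$. As $\varepsilon\searrow0$, the discs $f(t)$ with $t\in[1,2]$ can therefore accumulate only at embedded free boundary minimal discs in the ball. These are equatorial by Nitsche's theorem \cite{Nit}. In particular, $\Ll(f(1))\le\ell$ if $\varepsilon$ is small, and we can repeat the argument starting at time $1$.

By induction, $T=\infty$, \eqref{hyp} holds for all times, and for $t\ge1$ each $f(t)$ is as close to an equatorial disc in $C^4$ as we wish. By Proposition~\ref{criterion}(iii), the flow converges to a Willmore disc with \eqref{bc1} and \eqref{bc3}. On an analytic support, such a surface is minimal if it is sufficiently $W^{4,2}$-close to a given free boundary minimal surface \cite[Corollary~1.4]{DRSS}. All equatorial discs are congruent under rotations, so the limit is minimal for small $\varepsilon$. It is therefore equatorial.
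\end{proof}

\appendix

\section{Higher regularity and full convergence}

\begin{lemma}\label{higher}
Consider a flow on $[t_0-\sigma,t_0]\subseteq(0,T)$ with $|A|\le1$ and $\W+\Ar+|\lambda|+v\le\Lambda$. In the area-preserving case, assume also that $\W\ge\Lambda^{-1}$. Then $\|\nabla^kA(t_0)\|_\infty\le C(k,\sigma,\Lambda)$ for all $k$.
\end{lemma}

\begin{proof}
Let $\partial_tf=V\nu$. Integrating \eqref{en} bounds $\int\|V\|_{2,2}^2\dd t$. By \eqref{sob},
\[
\int_t^{t_0}\big(\|V\|_\infty+\|\nabla V\|_2\big)\le C(t_0-t)^{1/2}.
\]
So for $t$ near $t_0$, the map $f(t)$ and its metric are uniformly close to those at time $t_0$. The normals are close in $L^2$. As they are uniformly Lipschitz, they are also uniformly close.

Cover $f(t_0)$ by patches as in Lemma~\ref{patch}. Their number can be bounded in terms of the area. The lifting argument of that lemma shows that, on a time interval of uniform length before $t_0$, each $f(t)$ is a graph in the same charts, over slightly smaller domains. By Lemma~\ref{elliptic} and $\omega\partial_tu=V$, we have $\|u\|_{W^{4,2}}+\|\partial_tu\|_{L^2}\le C$ at each time. Interpolation gives
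\begin{equation}\label{timeholder}
\|u(t)-u(s)\|_{W^{\beta,2}}\le C|t-s|^{1-\beta/4}\qquad\text{for }0\le\beta\le4 .
\end{equation}
By the Sobolev embedding, $u$ is bounded in $\Cp^{2+\alpha}$.

In the area-preserving case, take fixed cutoff functions in the variables $x$ of the patches and normalize them to a partition of unity. Then the integrals in \eqref{mult} become sums of integrals over fixed domains. The interior integrands are polynomials of degree at most two in $D^3u$, with coefficients smooth in $(x,u,Du,D^2u)$. The boundary integrands involve at most two derivatives. So \eqref{timeholder} with $\beta=3$ bounds $\lambda$ in $\Cp^\alpha$.

Now regard \eqref{ana} as a linear problem for $u$. Its coefficients and data are bounded in $\Cp^\alpha$ in the interior, and in $\Cp^{1+\alpha}$ in the third-order boundary condition. The local Schauder estimates of \cite{Sol} bound $u$ in $\Cp^{4+\alpha}$ on smaller cylinders. For $k\ge4$, bounds in $\Cp^{k+\alpha}$ in all patches bound $\lambda$ in $\Cp^{k-3+\alpha}$, and then $u$ in $\Cp^{k+1+\alpha}$. Induction completes the proof.
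\end{proof}

\begin{lemma}\label{loja}
In Proposition~\ref{criterion}(iii), the whole flow converges smoothly if $M$ is analytic.
\end{lemma}

\begin{proof}
We follow Simon's method \cite{Sim83}, with the following form of his inequality \cite[Theorem~2.1]{DRSS}. Let $\mathcal E$ and $\mathcal G$ be analytic maps from an open subset of a Banach space to $\R$ and to a second Banach space. Suppose that $\|\mathcal E'\|\le C\|\mathcal G\|$ and that $\mathcal G'(x_0)$ is Fredholm. Then $|\mathcal E-\mathcal E(x_0)|^{1-\theta}\le C\|\mathcal G\|$ near $x_0$, for some $\theta\in(0,\frac12]$.

Let $f_\infty$ be the limit along a sequence $t_j$, with multiplier $\lambda_\infty$, and take the map \eqref{gauge} for $f_\infty$. In the area-preserving case we work near $(0,\lambda_\infty)$ in $\{u\in W^{4,2}(\Sigma)\mid u_2=0\text{ on }\partial\Sigma\}\times\R$. We set
\[
\mathcal E=2\W+\lambda\big(\Ar-\Ar(f_\infty)\big),\qquad\mathcal G=\big(V,\ \partial_\eta H-qH,\ \Ar-\Ar(f_\infty)\big)\in L^2(\Sigma)\times W^{\frac12,2}(\partial\Sigma)\times\R .
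\]
In the unconstrained case we put $\lambda=0$ and omit the last component.

The map $\Phi$ extends holomorphically in $z$ to a fixed complex disc, smoothly in $x$. So the coefficients in Lemma~\ref{graph} define analytic maps of $(u,Du,D^2u)$ in the Banach algebra $W^{2,2}$, which multiplies $L^2$ and $W^{1,2}$. Hence $\mathcal E$ and $\mathcal G$ are analytic. The bound $\|\mathcal E'\|\le C\|\mathcal G\|$ follows from \eqref{firstvar}. Up to nonvanishing factors, compact operators and finite-dimensional summands, the derivative of $\mathcal G$ is
\[
u\mapsto\big((\Delta-1)^2u,\ \partial_\eta(\Delta-1)u\big).
\]
This is an isomorphism, as one sees by solving two Neumann problems. Thus
\[
\big(\W(f(t))-\W(f_\infty)\big)^{1-\theta}\le Cv(t)
\]
whenever $f(t)$ is a graph over $f_\infty$ with $\|u\|_{C^4}\le\delta$, for some fixed $\delta>0$.

If $\W(f(t))=\W(f_\infty)$ at a finite time, the flow is stationary from then on. Otherwise, while $\|u\|_{C^4}\le\delta$,
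\[
-\frac{\mathrm d}{\mathrm dt}\big(\W-\W(f_\infty)\big)^\theta\ge cv\ge c\|\partial_tu\|_{L^2}.
\]
Start at $t_j$ with $j$ large. Then $\|u\|_{L^2}$ stays as small as we wish. Interpolating with the bounds of Proposition~\ref{criterion}(i), we get $\|u\|_{C^4}\le\delta/2$. So the flow remains in this neighborhood for all $t\ge t_j$, and $u(t)$ converges in $L^2$. By interpolation it converges smoothly.
\end{proof}

\end{document}
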